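\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fe}{\mathfrak e}
\newcommand{\sll}{\mathfrak{sl}}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\A}{\mathcal A}\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
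\newcommand{\Sc}{\mathcal S}\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\OO}{O}

\begin{document}
\title[Regularity of real and $p$-adic symmetric pairs]{Regularity and the Gelfand property of real and $p$-adic symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aizenbud and Gourevitch showed that a good symmetric pair over a local field $F$ of characteristic zero is a Gelfand pair if its descendants are regular. They conjectured that all symmetric pairs are regular. This was recently proved for $F=\C$, and we decide it for every other $F$.

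In Part 1 we prove that every real symmetric pair is tame, and regular as well. Hence every good real symmetric pair has the Gelfand--Kazhdan property.

In Part 2 we construct, over every non-Archimedean $F$, a good symmetric pair with $G=\GSp_4$ which is not regular and for which a unitary supercuspidal representation has multiplicity at least two.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $(G,H,\theta)$ be a symmetric pair over a local field $F$ of characteristic zero, and put $\sigma(g):=\theta(g^{-1})$. The method of Gelfand and Kazhdan bounds multiplicities on $G/H$ once $\sigma$ is known to fix all bi-$H(F)$-invariant Schwartz distributions on $G(F)$. Such a pair is called a \emph{GK-pair}. A necessary condition is that $\sigma$ preserve the closed double cosets, and then the pair is called \emph{good}.

By \cite[Theorem 7.4.5]{AG}, a good pair is a GK-pair provided that all its descendants are \emph{regular}. Conjectures 3 and 4 of \cite{AG} predict that the proviso can be dropped, and that in fact every pair is regular. We determine the fields over which these conjectures hold.

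\subsection{Main results}
The terminology is recalled in \S\ref{Prel}.

\begin{main}\label{A}
Let $F$ be Archimedean. Every symmetric pair over $F$ is linearly tame, tame and regular. Consequently a pair is a GK-pair if and only if it is good. For a good pair,
$$\dim\Hom_{H(F)}(\pi,\C)\cdot\dim\Hom_{H(F)}(\widetilde\pi,\C)\le1$$
for every irreducible Casselman--Wallach representation $\pi$ of $G(F)$, and $\dim\Hom_{H(F)}(\pi,\C)\le1$ if $\pi$ is unitarizable.
\end{main}

Neither $G$ nor $H$ is assumed to be connected.

\begin{main}\label{B}
Let $F$ be non-Archimedean. The group $G=\GSp_4$ has an involution $\theta$ over $F$ such that, with $H=G^\theta$:
\begin{enumerate}
\item[(i)] the pair $(G,H,\theta)$ is good;
\item[(ii)] it is not regular;
\item[(iii)] $\dim\Hom_{H(F)}(\pi,\C)\ge2$ for some irreducible unitary supercuspidal $\pi$. In particular it is not a GK-pair.
\end{enumerate}
\end{main}

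\begin{corollary*}
Each of Conjectures 3 and 4 of \cite{AG} holds over $F$ if and only if $F$ is Archimedean.
\end{corollary*}

\subsection{Related work}
Regularity of several families of pairs was established in \cite{AG,AG2,Aiz,AS}. Carmeli \cite{Car} developed a cohomological test for goodness. Over $\R$, Theorem \ref{A} turns it into a test for the GK property.

Over $\C$, following Rubio's reduction \cite{Rub}, regularity was proved by Li, Xiao and Yu \cite{LXY} and, for connected $G$, by Ge \cite{Ge}. We use one result of \cite{LXY} (Theorem \ref{Complex} below), only for the simple factors which carry a complex structure. We also borrow from these two papers the idea of testing a distribution against Gaussians, which leads to the invariant theory of a commuting scheme. Our reduction to indecomposable pairs is analogous to \cite[\S2]{LXY}. The homogeneity argument of \S\ref{Homog} goes back to \cite{Sek} and \cite{AG}.

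The real case differs from the complex one in an essential way. Over $\C$ one shows that the automorphisms which fix the invariant polynomials also fix the invariant distributions. Over $\R$ this is false, since there are several classes of Cartan subspaces and a complex orbit splits into several real ones. Theorem \ref{Vis} is the replacement. Its proof requires new arguments for Pfaffians in the classical types, and for the types EIII, EVI and EVII.

Rader and Rallis \cite{RR} found that orbital integrals need not be dense among the invariant distributions on a $p$-adic symmetric space of rank one. Theorem \ref{B} exploits a failure of this kind. The derived pair of our example is $(\Sp_4(F),\SL_2(E))$, which was studied by Zhang \cite{Zh1}. We do not decide the $p$-adic conjectures under additional assumptions, such as $G$ being semisimple and simply connected.

\subsection{Structure of the paper}
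Section \ref{Prel} collects definitions. In \S\ref{Red} we reduce Theorem \ref{A} to Proposition \ref{Key}, which concerns indecomposable pairs. That proposition is proved in \S\ref{Homog} for complex and nice pairs, in \S\ref{Class} for the remaining classical pairs and in \S\ref{Exc} for the remaining exceptional ones. Section \ref{Padic} proves Theorem \ref{B} and depends only on \S\ref{Prel}. Appendix \ref{Tab} tabulates the nilpotent orbits used in \S\ref{Exc}.

\part{Archimedean fields}
\section{Preliminaries and notation}\label{Prel}
\subsection{Symmetric pairs}
We follow \cite{AG}. A symmetric pair consists of a reductive group $G$ over $F$, an involution $\theta$ and $H=G^\theta$. The $(-1)$-eigenspace of $\theta$ in $\g$ is $\g^\sigma$, and $\Sc^*$ stands for Schwartz distributions.

Let a reductive group $K$ act on $X$. An automorphism of $X$ is \textbf{admissible} if it normalizes the image of $K(F)$, has its square in that image, and preserves each closed $K(F)$-orbit. A pair is \textbf{tame} if the admissible automorphisms of the $H\times H$-variety $G$ fix all invariant Schwartz distributions. It is \textbf{linearly tame} if the same holds for the admissible linear automorphisms of the $H$-module $\g^\sigma$.

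Let $Q(\g^\sigma)$ be the invariant complement to the $H$-fixed vectors, and let $R(\g^\sigma)$ be the set of its non-nilpotent elements. An element $g\in G(F)$ is admissible if $g\sigma(g)$ is central and $\Ad(g)|_{\g^\sigma}$ is admissible. The pair is \textbf{regular} if every admissible $g$ which acts trivially on $\Sc^*(R(\g^\sigma))^{H(F)}$ also acts trivially on $\Sc^*(Q(\g^\sigma))^{H(F)}$.

\begin{theorem}[{\cite[\S\S7.1--7.4, \S8.1, Appendix E]{AG}}]\label{AGimp}
If all symmetric pairs over $F$ are linearly tame, then they are all tame and regular. A good tame pair is a GK-pair. A GK-pair is good, and satisfies the two inequalities of Theorem \ref{A} for irreducible admissible representations.
\end{theorem}

\begin{theorem}[Descent, {\cite[\S3.1]{AG}}]\label{Desc}
Let a reductive group over $\R$, with group of real points $K$, act on a smooth affine variety $X$. Let $\rho$ be a finite-dimensional representation of $\pi_0(K)$. Suppose that $(\Sc^*(N_x)\otimes\rho)^{K_x}=0$ for each $x\in X(\R)$ with closed orbit, where $N_x$ is the normal space to the orbit. Then $(\Sc^*(X(\R))\otimes\rho)^K=0$.
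\end{theorem}

\subsection{Reduced pairs}
A \textbf{reduced pair} is a real semisimple Lie algebra $\g$ with an involution $\theta$ such that $\h=\g^\theta$ contains no non-zero ideal of $\g$. We write $\q=\g^\sigma$ and denote the Killing form by $B$. Centralizers are written $\q^x$, $\h^x$. A reductive Lie algebra with an involution is canonically the sum of its center, a reduced pair and a semisimple ideal fixed by the involution. Its $(-1)$-eigenspace is then $\z\oplus\q$, with $\z$ central.

We use the standard theory of \cite{KR,Sek}. The semisimple elements are dense in $\q$, and they are the elements with closed orbits. Commuting semisimple elements lie in a common Cartan subspace $\fa$. The normalizer of $\fa$ acts on it through a finite group, and $\h$-invariant polynomials restrict injectively to $\fa$. The nilpotent cone is cut out by the homogeneous invariant polynomials of positive degree, and has finitely many orbits. Each nilpotent $e\in\q$ belongs to a \textbf{normal triple} $(e,h,f)$, that is, an $\sll_2$-triple with $h\in\h$ and $f\in\q$.

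\begin{notation}
For a reduced pair let $\bG$ be the simply connected algebraic group over $\R$ with Lie algebra $\g$, and let $H_0$ be the image of $\bG^\theta(\R)$ in $\Aut(\g)$. Let $\A$ be the group of automorphisms of $\g$ which commute with $\theta$ and fix all $\h$-invariant polynomials on $\q$.
\end{notation}

Since $\bG^\theta$ is Zariski connected, $H_0$ is an open normal subgroup of finite index in $\A$.

\section{Visible representations}\label{Red}
\begin{definition}
A finite-dimensional representation $\rho$ of $\A/H_0$ is \textbf{visible} if $\rho^{\A_z}\neq0$ for some semisimple $z\in\q$, and \textbf{invisible} otherwise. We put $\E(\rho):=(\Sc^*(\q)\otimes\rho)^{\A}$.
\end{definition}

\begin{theorem}\label{Vis}
For every reduced pair and every invisible $\rho$ we have $\E(\rho)=0$.
\end{theorem}

Here we show that this implies Theorem \ref{A}, and reduce it to the next statement.

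\begin{proposition}[Key Proposition]\label{Key}
Let $(\g,\theta)$ be an indecomposable reduced pair and let $\rho$ be irreducible and invisible. If all elements of $\E(\rho)$ are supported in the nilpotent cone, then $\E(\rho)=0$.
\end{proposition}

Both reductions rest on one lemma.

\begin{lemma}\label{Transfer}
Suppose that Theorem \ref{Vis} holds for $(\g,\theta)$. Let a group $K$ act on $\g$ by automorphisms commuting with $\theta$, and on a real vector space $\z$ through a finite linear group. Let $\rho$ be a representation of $K$ of finite dimension and finite image such that
\begin{enumerate}
\item[(i)] each element of $1\times H_0\subset\GL(\z)\times\Aut(\g)$ comes from $\ker\rho$;
\item[(ii)] $\rho^{K_z}=0$ for each $z\in\z\oplus\q$ whose component in $\q$ is semisimple.
\end{enumerate}
Then $(\Sc^*(\z\oplus\q)\otimes\rho)^K=0$.
\end{lemma}
\begin{proof}
Let $K'\subset K$ be the preimage of $1\times\A$, and let $N$ be the kernel of $K'\to\A$. Let $z\in\q$ be semisimple and let $\fa\ni z$ be a Cartan subspace. The stabilizer in $K$ of a generic point of $\z\oplus\fa$ fixes this space pointwise. It therefore fixes all invariant polynomials and lies in $K'_z$. By (ii), $\rho^{K'_z}=0$.

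By (i) and Mackey's formula, $\Ind_{K'/N}^{\A}(\rho^N)$ is an invisible representation of $\A/H_0$. Frobenius reciprocity now gives $(\Sc^*(\q)\otimes\rho)^{K'}=0$. As $K'$ acts trivially on $\z$, pairing with test functions on $\z$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} from Theorem \ref{Vis}]
By Theorem \ref{AGimp} it suffices to prove linear tameness, and by restriction of scalars we may take $F=\R$. Write $\g^\sigma=\z\oplus\q$, and let $\h\oplus\q$ be the reduced pair of $G$. Let $\tau$ be an admissible linear map which is not in the image of $H(\R)$. Together with this image it generates a group $K$, in which the image has index two. Let $\rho$ be the corresponding sign character.

The Lie algebra of $K$ is $\h$, so $\tau$ normalizes $\h$ and preserves $\z$ and $\q$. It preserves $B|_\q$, because it preserves the semisimple orbits. It preserves $B|_\h$, which is the sum of the trace forms of $\h$ on $\h$ and on $\q$. The identity $B(a,[x,y])=B([a,x],y)$ now shows that $\tau$ is an automorphism of $\h\oplus\q$.

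Apply Lemma \ref{Transfer}. Condition (i) holds because $\bG^\theta(\R)$ maps to $H(\R)$, and (ii) is the admissibility of $\tau$. Thus no non-zero invariant distribution changes sign under $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Vis} from Proposition \ref{Key}]
We use induction on $\dim\q$ and take $\rho$ irreducible. The group $\A$ fixes the Killing form on $\q_i$ for each indecomposable factor $\g_i$. Hence $\A=\prod\A_i$ and $\rho=\boxtimes\rho_i$. Some $\rho_i$ is invisible, and $\E(\rho_i)=0$ implies $\E(\rho)=0$. So we may assume that the pair is indecomposable.

Let $z\in\q$ be semisimple and non-zero. The normal space to its orbit is $\q^z=\z\oplus\q'$, where $\g'$ is the reduced pair of $\g^z$ and $\dim\q'<\dim\q$. Lemma \ref{Transfer} applies to $\g'$ and $K=\A_z$. Indeed, (i) holds because $\bG'^\theta(\R)$ maps to $H_0$ and centralizes $\z$. For (ii), let $z'\in\q^z$ be semisimple and let $\fa$ be a Cartan subspace containing $z$ and $z'$. Then $K_{z'}\supset\A_a$ for generic $a\in\fa$.

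Now let $p$ be a homogeneous invariant polynomial of positive degree. By Theorem \ref{Desc} the elements of $\E(\rho)$ vanish on the affine open set $\{p\neq0\}$. So they are supported in the nilpotent cone, and Proposition \ref{Key} applies.
\end{proof}

In \S\S\ref{Homog}--\ref{Exc} we keep the assumptions of Proposition \ref{Key}.

\section{Applications of homogeneity}\label{Homog}
\subsection{Restriction to a slice}
Let $(e,h,f)$ be a normal triple, and let $\g(k)$, $\h(k)$, $\q(k)$ be the eigenspaces of $\ad h$. The element $e$ is \textbf{distinguished} if $\q^e\cap\g(0)=0$. We identify $\q^f$ with $(\q^e)^*$, and grade $\Sym(\q^f)$ by giving a vector of weight $-k$ the \textbf{degree} $1+k/2$. If $d_1,d_2,\dots$ are the degrees of a basis of $\q^f$, the \textbf{defect} of $e$ is $\df(e):=\dim\q-2\sum d_i$. Since $\dim(\q^e\cap\g(k))=\dim\q(k)-\dim\h(k+2)$ for $k\ge0$, we get
\begin{equation}\label{def}
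\df(e)=\sum_{k>0}k\bigl(\dim\h(k)-\dim\q(k)\bigr)-\dim\q(0)-\dim\q(1)=\tr(\ad h|_{\h^e})-\dim\q.
\end{equation}

\begin{proposition}\label{Slice}
Suppose that $\E(\rho)\ne0$. Then there are a normal triple $(e,h,f)$, an integer $j\ge0$ and a non-zero $P\in\Sym(\q^f)\otimes\rho$ such that:
\begin{enumerate}
\item[(i)] $e$ is distinguished;
\item[(ii)] $P$ has degree $\df(e)/2-j$, so that $\df(e)\ge0$;
\item[(iii)] $|\det(c|_{\q^f})|\cdot cP=P$ for each $c\in\A$ which fixes the triple;
\item[(iv)] the part of $P$ of highest order, viewed as a polynomial on $\q^e$, is annihilated by $\h^e\cap\g(k)$ for $k>0$;
\item[(v)] if $B|_\q$ is split, $\theta\in\A$ and $\rho(\theta)=1$, then $j$ is even.
\end{enumerate}
\end{proposition}
\begin{proof}
The space $\E(\rho)$ is stable under the Fourier transform, under multiplication by $B(z,z)$ and under the Laplacian $\Box$ of $B$. The last two operators generate $\sll_2$, whose Cartan element is the Euler operator plus $\frac12\dim\q$. A tempered distribution has finite order, so multiplication by $B(z,z)$ is locally nilpotent on $\E(\rho)$. By the Fourier transform, so is $\Box$. Hence $\E(\rho)$ is a sum of finite-dimensional $\sll_2$-modules \cite[Appendix C]{AG}.

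Choose a non-zero $\xi\in\E(\rho)$ of weight $j\ge0$. As a generalized function it is homogeneous of degree $j-\frac12\dim\q$. Let $e$ lie in an orbit of maximal dimension in its support. The slice $e+\q^f$ is transversal to the orbits and meets the support only at $e$. So the restriction of $\xi$ to the slice is $P(\partial)\delta_e$ with $P\neq0$. This gives (iii). The transformations $t\Ad(t^{-h/2})$, $t>0$, fix $e$ and act on $\q^f$ with exponents $d_i$, which gives (ii).

The part of $P$ of highest order is the transversal symbol of $\xi$ on the conormal space $\q^e$. It is fixed by the unipotent elements of the stabilizer of $e$, which gives (iv). If $e$ were not distinguished, $B$ would be non-zero on $\q^e$. Since $\Box$ multiplies the symbol by $B|_{\q^e}$, no power of $\Box$ would kill $\xi$. This proves (i).

In (v), $\xi$ is an even function. The Fourier transform along a Lagrangian subspace turns the action of $\sll_2$ into the derivative of the linear action of $\SL_2(\R)$ on $\R^{\dim\q/2}\otimes\R^2$. So $-1\in\SL_2(\R)$ fixes $\xi$. In a finite-dimensional module it acts on weight $j$ by $(-1)^j$.
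\end{proof}

\subsection{Complex pairs and nice pairs}
An indecomposable reduced pair either is an indecomposable complex pair viewed over $\R$, or has an indecomposable complexification.

\begin{theorem}[{\cite[\S1.1, and condition (F) in \S2]{LXY}}]\label{Complex}
Let $(\g,\theta)$ be an indecomposable complex pair. Let $\xi$ be an $\h$-invariant tempered distribution on $\q$ such that $\xi$ and its Fourier transform are supported in the nilpotent cone. Then $\xi$ is fixed by all complex automorphisms of $(\g,\theta)$ which fix the invariant polynomials.
\end{theorem}

For a complex pair the elements of $\A$ fix the complex Killing form on $\q$, so they are complex linear. By Theorem \ref{Complex} the elements of $\E(\rho)$ take values in $\rho^\A=0$.

From now on $(\g_\C,\h_\C)$ is indecomposable. It is called \textbf{nice} if it is one of
$$(\mathfrak s\oplus\mathfrak s,\mathfrak s),\quad(\sll_n,\so_n),\quad(\sll_{2n},\mathfrak s(\gl_n\oplus\gl_n)),\quad(\spp_{2n},\gl_n),\quad(\so_{n+k},\so_n\oplus\so_k)\ \ (|n-k|\le2),$$
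or has type EI, EII, EV, EVIII, FI or G. In a nice pair all distinguished nilpotent elements have negative defect (\cite{Sek}; see \cite[\S5.2]{Aiz}). So $\E(\rho)=0$ by Proposition \ref{Slice}.

By Cartan's classification there remain the types EIII, EIV, EVI, EVII, EIX, FII and the classical types
\begin{equation}\label{list}
\begin{array}{lll}
\text{AII}\ (\sll_{2n},\spp_{2n}),&\text{AIII}\ (\sll_{n+k},\mathfrak s(\gl_n\oplus\gl_k)),\ n>k,&\text{DIII}\ (\so_{2n},\gl_n),\ n\ge5,\\[2pt]
\multicolumn{3}{l}{\text{BDI}\ (\so_{n+k},\so_n\oplus\so_k),\ n\ge k+3,\qquad\text{CII}\ (\spp_{2n+2k},\spp_{2n}\oplus\spp_{2k}).}
\end{array}
\end{equation}

\section{Classical pairs}\label{Class}
\subsection{The ring of commuting pairs}
Fix a Cartan involution $\vartheta$ commuting with $\theta$. Let $\q_1$ and $\q_2$ be its $(+1)$- and $(-1)$-eigenspaces in $\q$. The group $U:=\A^\vartheta$ is compact, and $U/U_0=\A/H_0$, where $U_0:=U\cap H_0$.

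\begin{notation}
Let $\cR$ be the ring of complex polynomials in $(x,y)\in\q_1\oplus\q_2$, modulo the ideal generated by the coordinates of $[x,y]$. An irreducible representation of $U$ is \textbf{detected} if it has a non-zero vector fixed by the stabilizer of some commuting pair $(x,y)\in\q_1\oplus\q_2$.
\end{notation}

An irreducible submodule of $\cR$ which does not vanish at some commuting pair is detected. The ring $\cR$ need not be reduced, and all identities below are proved in $\cR$ itself. Part (i) of the next lemma is a real version of the Gaussian criterion of \cite[\S3]{LXY} and \cite[\S2]{Ge}.

\begin{lemma}\label{Gauss}
(i) If $\E(\rho)\ne0$, then $\rho$ occurs in $\cR^{U_0}$.

(ii) A detected representation of $U/U_0$ is visible.
\end{lemma}
\begin{proof}
(i) Put $|z|^2=-B(z,\vartheta z)$. For $0\ne\xi\in\E(\rho)$ and a polynomial $p$, set $\ell(p)=\xi(pe^{-|z|^2})\in\rho$. The map $\ell$ is $U$-equivariant, and it is non-zero because Hermite functions are dense. Let $d$ be the least degree in which it is non-zero.

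For $a\in\h^{-\vartheta}$, the linear vector field $\partial_a$ satisfies $\partial_a|z|^2=4B(a,[x,y])$. Invariance of $\xi$ gives $4\ell(B(a,[x,y])p)=\ell(\partial_ap)$, which is zero if $\deg p=d-2$. So in degree $d$ the map $\ell$ factors through $\cR$.

(ii) If $[x,y]=0$, then $z=x+y$ is semisimple, with elliptic part $x$ and hyperbolic part $y$. So $\A_z=\A_x\cap\A_y$ is $\vartheta$-stable, and $U_x\cap U_y$ meets all its components.
\end{proof}

For the pairs \eqref{list}, the Key Proposition therefore follows from the next one.

\begin{proposition}\label{Detect}
For the pairs \eqref{list}, all irreducible constituents of $\cR^{U_0}$ are detected.
\end{proposition}

\subsection{Matrix models}
Replacing $y$ by $iy$, we regard $x$ and $y$ as elements of the compact form of $\g_\C$, acting on the standard complex module $V$. Put $\theta_1=\vartheta$, $\theta_2=\vartheta\theta$ and $\theta_3=\theta$.

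If $V$ is orthogonal or symplectic, each element of $U$ is conjugation by an isometry. (For $\so_8$, the subalgebras $\so_7$ and $\so_6\oplus\so_2$ are not stable under triality.) So $\theta_i=\Ad\gamma_i$, where the isometries $\gamma_i$ satisfy $\gamma_i^2=\pm1$ and $\gamma_2=\gamma_1\gamma_3=\pm\gamma_3\gamma_1$. In type A, either $\theta_i=\Ad\gamma_i$ with $\gamma_i^2=1$, or $-\theta_i$ is transposition for a bilinear form on $V$. In the latter case there is no $\gamma_i$.

The matrix $x$ commutes with $\gamma_1$, the matrix $y$ commutes with $\gamma_2$, and each of them anticommutes with the other two $\gamma_i$.

Let $L\subset\GL(V)$ be the group which preserves all the forms and all the $\gamma_i$. Then $\cR^{U_0}\subset\cR^{L^\circ}$. Running through the signs, and using $\tr\gamma_3\ne0$ in types AIII and BDI, we find the following possibilities for $L$, with sizes omitted:
$$\begin{array}{c|c|c|c|c}
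\text{AII}&\text{AIII}&\text{BDI}&\text{CII}&\text{DIII}\\\hline
\GL,\ \Sp^2&\GL^4,\ \Sp^2,\ \OO^2&\GL^2,\ \OO^4&\GL^2,\ \Sp^4,\ \Sp&\GL^2,\ \Sp,\ \OO
\end{array}$$

We use the first fundamental theorem of invariant theory in two forms \cite{Pro,Lop}.
\begin{itemize}
\item The ring $\cR^L$ is generated by the traces of words in $x$, $y$ and the $\gamma_i$. This is the theorem on tuples of matrices under a classical group, since the tuple $(\gamma_i)$ has a closed orbit with stabilizer $L$.
\item Let $L=\prod\OO(V_i)$ act by conjugation on matrices on $\bigoplus V_i$, and let $V'$ be a sum of some of the $V_i$. The semi-invariants of character $\det_{V'}$ are generated over the invariants by the polarized Pfaffians $\Pf(s_1\cdots s_r)$, where $2r=\dim V'$. Here the $s_i$ are skew operators on $V'$ in the algebra generated by the matrices, their transposes and the projections to the $V_i$.
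\end{itemize}
Products inside $\Pf$ are taken in the symmetric algebra. In the second statement, contraction with volume tensors produces closed loops, which are traces, and paths joining two slots of the volume tensors, which are the $s_i$.

\subsection{Traces}
\begin{lemma}\label{Traces}
The ring $\cR^L$ is generated by $U$-invariant elements together with
$$u_a=\tr(\gamma_1x^a),\qquad v_a=\tr(\gamma_2y^a)\qquad(a>0),$$
whenever these are defined. All its irreducible constituents are detected.
\end{lemma}
\begin{proof}
Over $\cR$ each word is proportional to $\gamma x^ay^b$, with $\gamma=1$ or $\gamma=\gamma_i$. By cyclicity its trace vanishes if $a>0$ and $\gamma$ anticommutes with $x$, and similarly for $y$. The elements $\tr(x^ay^b)$ are proportional to the coefficients of $\tr(sx+ty)^{a+b}$, so they are fixed by $U\subset\A$. This proves the first claim.

Constituents of polynomials in $x$ alone, or in $y$ alone, are detected. This settles type AII, where only one of $\gamma_1,\gamma_2$ exists, and type AIII when neither exists.

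In the other cases $U$ acts on $\End V$ by automorphisms or anti-automorphisms. It multiplies $\gamma_i$ by a sign $\chi_i$, and $\chi_1\chi_2=\chi_3$. Conjugation by $\gamma_3$ shows that $u_a$ and $v_a$ can be non-zero only for even $a$ if the $\gamma_i$ commute, and only for odd $a$ otherwise. Hence $u_a$ has character $\chi_1$ and $v_a$ has character $\chi_2$.

It remains to treat $\chi_3$, when some $u_a$ and some $v_b$ are non-zero and all three $\chi_i$ are non-trivial. Then $\tr\gamma_i=0$ for all $i$, so the type is CII or DIII.

Suppose that the $\gamma_i$ anticommute. Transposing $u_a$ and $v_b$ gives $\gamma_1^2=\gamma_2^2=-1$. So the type is DIII, and the real form of $V$ is $\mathbb H^m$, $m\ge3$, with $\gamma_1,\gamma_2$ acting as quaternion units. Let $x$ be $\gamma_1$ on the first summand and $y$ be $\gamma_2$ on the second, both extended by zero. They commute, and $u_1v_1\ne0$.

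Suppose that the $\gamma_i$ commute. Transposition gives $\gamma_i^2=1$. So the type is CII, and the four joint eigenspaces are symplectic of the same dimension $2m$. If $m\ge2$, take $x$ supported on two planes in an eigenspace of $\gamma_1$, and $y$ supported on two planes in an eigenspace of $\gamma_2$, with all four planes orthogonal. Then $xy=yx=0$ and $u_2v_2\ne0$.

If $m=1$, the self-adjoint operator $x^2$ is scalar on each joint eigenspace. By cyclicity of the trace it is a scalar $s_\pm\in\cR$ on each eigenspace of $\gamma_1$. Since $y$ exchanges these eigenspaces and commutes with $x^2$, we have $(s_+-s_-)y=0$. As $u_{2a}=4(s_+^a-s_-^a)$, all products $u_av_b$ vanish and $\chi_3$ does not occur.
\end{proof}

\subsection{Pfaffians}
For a matrix $a$ put $D_as=as+sa^t$, and extend $D_a$ to a derivation of the symmetric algebra on skew matrices. If $\tr a=0$, then $\Pf\circ D_a=0$. Hence, for any skew $Y$ and any monomial $\nu$,
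\begin{equation}\label{pf}
(k+1)\Pf(Y^k\cdot D_aY\cdot\nu)=-\Pf(Y^{k+1}\cdot D_a\nu).
\end{equation}

\begin{proof}[Proof of Proposition \ref{Detect}]
By Lemma \ref{Traces} only the non-trivial characters of $L/L^\circ$ remain, for $L=\OO^2$, $\OO^4$ and $\OO$. Put $\cZ=\C[x^2,y^2]$. Its elements are symmetric matrices which commute with all words. In Steps 1--3, $V_\pm$ are the eigenspaces of $\gamma_3$, with $\dim V_+>\dim V_-$, and $\pi_\pm$ are the projections onto them.

\smallskip
Step 1. The characters which occur in types AIII and BDI.

If $L=\OO^2$, then $\bG(\R)=\SL_{n+k}(\R)$, and $U_0$ contains the image of $S(\OO(n)\times\OO(k))$. So only $\det_V$ has to be considered.

If $L=\OO^4$, then $\bG$ is a spin group. We claim that only the characters $\det_{V'}$ occur, where $V'$ is the sum of an even number of the four joint eigenspaces. This is vacuous if one of these spaces is zero. Otherwise take the Clifford product of four unit vectors, one from each space. Two of them are negative for the real form defining $\g$, and two of them are negated by $\gamma_3$. So the product lies in $\bG^\theta(\R)$. It acts as a product of four reflections, which proves the claim.

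\smallskip
Step 2. The character $\det_V$ does not occur in these two types.

Put $(X,Y)=(x,\gamma_3y)$ in type AIII and $(X,Y)=(\gamma_1x,y)$ in type BDI. These matrices are skew, they exchange $V_+$ and $V_-$, and $XY=-YX$. The skew elements of the algebra of words are spanned by elements which exchange $V_+$ and $V_-$ and by the elements $\phi\pi_\pm XY$, $\phi\in\cZ$.

We show by descending induction on $k$ that $\Pf(Y^k\cdot\nu)=0$ for every monomial $\nu$ in these elements. If $\nu$ has no factor $\phi\pi_+XY$, then $V_+$ is isotropic for all the factors. Since $\dim V_+>\frac12\dim V$, the Pfaffian vanishes. If $\nu$ has such a factor, that factor equals $D_aY$ for the traceless matrix $a=\frac12\phi\pi_+X$. Then \eqref{pf} reduces the claim to the case of $k+1$.

\smallskip
Step 3. Type BDI, with $V'=V_1\oplus V_2$ a sum of two joint eigenspaces.

Exactly one of $x$, $y$, $xy$ has a block $m\colon V_1\to V_2$. The words from $V_1$ to $V_2$ span $m\cZ$, and the words from $V_i$ to itself are symmetric. So the semi-invariants vanish unless $\dim V_1=\dim V_2$, and in that case they form the module $p\cR^L$, where $p=\det m$.

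We claim that $p$ is either zero in $\cR$ or non-zero at a commuting pair. For a block of $x$ or of $y$, set the other variable to zero. A block of $xy=yx$ factors through each of the other two eigenspaces. So $p=0$ unless both of them have dimension at least $c=\dim V_1$. If they do, take $x=J\otimes1\otimes1$ and $y=1\otimes J\otimes1$ on a subspace $\R^2\otimes\R^2\otimes\R^c$, where $J$ is the rotation by $\pi/2$. Then $m$ is invertible.

Note that $\chi_3=1$. If also $\chi_1=1$, then $U$ acts through $L$, so it acts on $p\cR^L$ by the character of $p$, and we are done.

If $\chi_1\ne1$, each of $V_\pm$ splits into two halves of equal dimension. So $p\ne0$ is possible only for $V'=V_-$, and then $p$ spans a $U$-stable line. Up to a constant, $u_{2a}$ and $v_{2a}$ have the form $\tr\phi|_{V_1}-\tr\phi|_{V_2}$ with $\phi\in\cZ$. Multiply the identity $m\phi|_{V_1}=\phi|_{V_2}m$ by the adjugate of $m$ and take traces. This gives $pu_{2a}=pv_{2a}=0$. So $U$ again acts on $p\cR^L$ by the character of $p$.

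\smallskip
Step 4. Type DIII, with $L=\OO_n$.

Here $V=\C^2\otimes\C^n$, $x=\gamma_1\otimes X$ and $y=\gamma_2\otimes Y$, where $X$ and $Y$ are skew and $XY=-YX$. The group $U$ acts through $\OO_n$ and the sign changes of $X$ and $Y$. It acts trivially on $\cR^L$, since $u_a=v_a=0$. We may assume that $n=2r$.

With $\cZ=\C[X^2,Y^2]$, the skew words span $\cZ X+\cZ Y+\cZ XY$. For $a=\frac12\phi X$ we have $D_aY=\phi XY$. Moreover $D_a$ kills $\cZ X$ and maps each of $\cZ Y$, $\cZ XY$ into the other. The induction of Step 2 therefore shows that a Pfaffian with an odd number of factors from $\cZ XY$ vanishes.

Each of the other Pfaffians has the same character as some $\Pf(X^i\cdot Y^{r-i})$. The latter is non-zero when $X$ and $Y$ have ranks $2i$ and $2r-2i$ and orthogonal images, and then $x$ and $y$ commute.
\end{proof}

\section{Exceptional pairs}\label{Exc}
\subsection{Component groups}
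Let $\A_\C$ be the group of automorphisms of $\g_\C$ which commute with $\theta$ and fix the invariant polynomials on $\q_\C$. It equals $\Ad\bG^\theta(\C)$ in types EIV, EVI, EIX and FII. (In type EIV the element $\theta$ is excluded, since it negates the cubic invariant.)

In types EIII and EVII it contains $\Ad\bG^\theta(\C)$ with index two. The other component exchanges the two irreducible summands $\q^\pm$ of $\q_\C$, and in type EIII it consists of outer automorphisms. Except in type EIV, $\A_\C$ is the full centralizer of $\theta$.

In types EIV, EIX and FII the group $\bG^\theta$ acts faithfully on $\g$. So $\A=H_0$, and there is no invisible irreducible representation. For the other three types we define a sign character $\chi$ of $\A$. In types EIII and EVII it is the sign of the component in $\A_\C$. In type EVI it is the character with kernel $H_0$; here $[\A:H_0]\le2$ because the center of $\bG$ has order two.

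\begin{lemma}
In types EIII, EVI and EVII we have $\rho=\chi\ne1$.
\end{lemma}
\begin{proof}
The trivial representation is visible. This settles type EVI. In type EIII the center of $\bG$ has odd order, so $\ker\chi=H_0$ as well.

In type EVII, $\Ad\bG^\theta$ is the quotient of $E_6^{sc}\times T$ by a group of order three, where $T$ is a one-dimensional torus. If $T$ is compact, $\ker\chi$ is connected. If $T$ is split, $\ker\chi$ has two components, and $\theta$ lies in the non-trivial one. In this case $\q^\pm$ are real and carry $E_6$-invariant cubic forms $N_\pm$. The functions $\operatorname{sgn}N_\pm$ span the representation of $\A$ induced from the non-trivial character of $\pi_0(\ker\chi)$. So every irreducible representation which is non-trivial on $\theta$ is realized in functions that do not vanish on the semisimple set. Such a representation is visible.
\end{proof}

\begin{lemma}\label{Tau}
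Let $(e,h,f)$ be a normal triple whose homomorphism $\varphi\colon\SL_2\to\bG$ satisfies $\varphi(-1)=1$. Then the triple is fixed by an element $\tau$ of a compact subgroup of $\A$ with $\chi(\tau)=-1$.
\end{lemma}
\begin{proof}
By \cite{Mos} there is a Cartan involution $\vartheta$ which commutes with $\theta$ and sends $(e,h,f)$ to $(-f,-h,-e)$. Put $t=\varphi(\diag(i,-i))$ and $w=\varphi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. These elements act on the triple as $\theta$ and $\vartheta$ do. Since $\varphi(-1)=1$, they are commuting involutions and $w\in\bG^\theta(\R)$. If $\chi(\vartheta)=-1$, take $\tau=\Ad(w)\vartheta$.

Otherwise $\theta=\Ad s$ and $\vartheta=\Ad s'$ for commuting elements $s,s'\in\bG(\C)$. The elements $z=ts$ and $z'=ws'$ have finite order, commute with each other and centralize the triple. As $\bG$ is simply connected, they lie in a maximal torus. Hence they lie in every maximal torus of their connected centralizer $M$.

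Choose such a torus with $h$ in its Lie algebra, and let $\iota$ be a Chevalley involution which inverts it. Then $\iota$ preserves $M$ and $\iota(h)=-h$. Triples in $\operatorname{Lie}M$ with conjugate neutral elements are conjugate. So $\tau=\Ad(m)\iota$ fixes the triple for some $m\in M$. This $\tau$ inverts $z$ and $z'$, hence it inverts $s$ and $s'$.

Let $D\subset\Aut(\g_\C)$ be the centralizer of $\theta$, $\vartheta$ and the triple. It contains $\tau$. On $D$ the complex conjugations with respect to $\g$ and to its compact form agree. So $D(\R)$ is compact and meets every component of $D$. Moving $\tau$ within its component, we may assume that $\tau\in D(\R)$. It still inverts $s$ and $s'$.

In type EIII, $\tau$ is outer, so $\chi(\tau)=-1$. In type EVII, $s$ has order four. So $\tau$ does not fix $s$, and $\chi(\tau)=-1$.

In type EVI we have $\A\ne H_0$, so $\Aut(\g)$ is disconnected. Thus $\g$ is $\fe_{7(7)}$ or $\fe_{7(-25)}$, and $s'$ has order four. An element of $H_0$ commuting with $\vartheta$ comes from the connected group $\bG(\R)^\vartheta$, so it fixes $s'$. Hence $\tau\notin H_0$.
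\end{proof}

\subsection{Proof of the Key Proposition in types EIII, EVI and EVII}
Suppose that $\E(\chi)\ne0$, and take $e$, $j$ and $P$ from Proposition \ref{Slice}. By Appendix \ref{Tab} the complex orbit of $e$ is one of the following. The number in brackets is $\df(e)/2$.
$$\begin{array}{ll}
\text{EIII}:&A_3\,[0],\quad 2A_2\,[0],\quad A_4\,[10];\\
\text{EVI}:&A_4+A_2\,[0],\quad D_5\,[0],\quad E_6(a_3)\,[1],\quad A_6\,[4],\quad E_6(a_1)\,[6],\quad E_6\,[4];\\
\text{EVII}:&2A_2\,[3],\quad(A_3+A_1)''\,[3],\quad A_4\,[15],\quad A_5''\,[15].
\end{array}$$
We exclude them in turn. The weights quoted below are read off from the appendix. For centralizers of triples see \cite[\S13.1]{Cart}.

\smallskip
Case 1. $2A_2$ in EVII.

Here $\dim\q(0)=18>16=\dim\h(2)$, so $e$ is not distinguished.

\smallskip
Case 2. $(A_3+A_1)''$ and $A_5''$ in EVII.

The trace of $h$ on $\q^+$ is real and non-zero, so complex conjugation cannot exchange $\q^+$ and $\q^-$. Thus the center of $\h$ is split, and so is $B|_\q$. As $\chi(\theta)=1$, Proposition \ref{Slice}(v) shows that $j$ is even. On the other hand, all weights of $h$ on $\q$ are $2$ modulo $4$, so all $d_i$ are even. Hence $j=\df(e)/2-\deg P$ is odd, a contradiction.

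\smallskip
Case 3. $A_3$ in EIII.

Here $P$ is a constant. By Proposition \ref{Slice}(iii), the centralizer of the triple in $\h_\C$ has trace zero on $\q^e$. The element $e$ is principal in a root subalgebra $\sll_4$ whose simple roots lie alternately in $\q^+$ and $\q^-$. Up to exchanging $\q^\pm$, the space $\q^e_\C$ is spanned by $e,e^3\in\sll_4$ and four vectors of weight $3$ in $\q^+$. These four are highest vectors of four-dimensional $\sll_4$-modules.

Let $Z\in\h_\C$ act on $\q^\pm$ by $\pm1$. Then $Z-\frac12\diag(1,-1,1,-1)$ centralizes $\sll_4$ and acts by $\frac12$ on each of the four vectors. Its trace on $\q^e$ is $2$, a contradiction.

\smallskip
In all remaining cases $h$ has even weights on the minuscule representation, so $\varphi(-1)=1$. Lemma \ref{Tau} gives an element $\tau$. Viewing $P$ in $\Sym(\q^f_\C)$, we have
\begin{equation}\label{odd}\tau P=-P.\end{equation}

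Case 4. $2A_2$ in EIII, and $A_4+A_2$, $D_5$, $E_6(a_3)$ in EVI.

Since $e$ is even and distinguished, all $d_i\ge2$. But $\deg P\le1$, so $P$ is a constant. This contradicts \eqref{odd}.

\smallskip
Case 5. $A_4$ in EIII and in EVII, and $E_6$ in EVI.

Restriction of invariant polynomials to $e+\q^f$ is injective and respects degrees, and $\tau$ fixes its image. In types EIII and EVI the $d_i$ are the degrees of the basic invariants, namely $2,4$ and $2,6,8,12$. So restriction is onto, and $\tau P=P$.

In type EVII the $d_i$ are $2,4,3,3$. The torus $\diag(t,t,t,t,t,t^{-5})\subset\SL_6$ centralizes the triple. It fixes the first two coordinates and acts on the last two with opposite non-zero weights. So its ring of invariants has generators of degrees $2,4,6$. These are the degrees of the basic invariants on $\q$, so this ring is the image of restriction. By Proposition \ref{Slice}(iii), $P$ is invariant under the torus. It is therefore determined by its pairing with this ring, and again $\tau P=P$.

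\smallskip
Case 6. $A_6$ in EVI.

The centralizer of the triple in $\Aut(\g_\C)$ is connected, of type $A_1$. Its Lie algebra lies in $\h_\C$ and annihilates $P$ by Proposition \ref{Slice}(iii). So $\tau P=P$.

\smallskip
Case 7. $E_6(a_1)$ in EVI.

The weights of $h$ are $0$ modulo $4$ on $\h$ and $2$ modulo $4$ on $\q$. Those on $\q^e$ are $2,6,10,10,14$. The connected centralizer of the triple is a one-dimensional torus, and the centralizer of this torus has derived algebra $\fe_6$. So $\tau$ preserves $\fe_6$.

Write $\fe_6=\spp_8\oplus\Lambda^4_0\C^8$, with the triple principal in $\spp_8$. The involution defining this decomposition is the only non-trivial automorphism of $\fe_6$ which fixes the triple. A basis of $\q^e_\C$ is formed by $e,e^3,e^5,e^7\in\spp_8$ and a vector $v\in\Lambda^4_0\C^8$ of weight $10$. By \eqref{odd}, $P$ is odd in the coordinate dual to $v$, which has degree $6$. Since $\deg P\le6$, $P$ is a multiple of this coordinate. By Proposition \ref{Slice}(iv), $v$ does not lie in $[\h^e\cap\g(4),\q^e]_\C$. We show that it does.

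Identify $\Lambda^4\C^8=\Lambda^4(\C[t]/t^8)$ with $\C[\mathsf e_1,\dots,\mathsf e_4]/(\mathsf h_5,\dots,\mathsf h_8)$, where $\mathsf e_i$ and $\mathsf h_i$ are the elementary and complete symmetric polynomials in four variables. Degree $d$ corresponds to weight $2d-16$, and $e^k$ acts by the power sum $\mathsf p_k$. Modulo $\mathsf p_1$ we have $\mathsf p_3=3\mathsf e_3$, and the only relation of degree six is $\mathsf e_3^2+2\mathsf e_2\mathsf e_4-\mathsf e_2^3$. Hence $\mathsf p_3\mathsf e_3\ne0$ in the cokernel of $e$.

So $e^3$ maps the weight $-10$ line of this cokernel injectively. Dually, it maps the vectors of weight $4$ in $\ker e$ onto $\C v$. Thus $v=[e^3,v']$ for some $v'\in\Lambda_0^4\C^8$ of weight $4$ which commutes with $e$. This is the required contradiction.

\smallskip
This completes the proof of Proposition \ref{Key}, and hence of Theorems \ref{Vis} and \ref{A}.\qed

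\part{Non-Archimedean fields}
\section{A good pair which is not a Gelfand pair}\label{Padic}
\subsection{The pair}
Let $F$ be non-Archimedean, with uniformizer $\varpi$, and let $E=F(\eps)$, $\eps^2\in F$, be its unramified quadratic extension. View $W=E^2$ as a space over $F$, with the symplectic form $\omega=\tr_{E/F}\circ\det$. Let $G=\GSp(W)$, with similitude character $\mu$. Multiplication by $\eps$ is a self-adjoint element of $G(F)$. Define
$$\theta(g):=\mu(g)^{-1}\eps g\eps^{-1},\qquad\text{so that}\qquad\sigma(g)=\mu(g)\,\eps g^{-1}\eps^{-1}.$$
This is an involution, and it inverts $\mu$. So an element of $H(F)$ either is $E$-linear with $\mu=1$, or is antilinear with $\mu=-1$. That is,
$$H(F)=H_1\rtimes\langle h_0\rangle,\qquad H_1=\SL_2(E),\qquad h_0(u_1,u_2)=(\bar u_1,-\bar u_2).$$
We have $\g^\sigma=F\oplus\q$, where $\q=Q(\g^\sigma)$ consists of the antilinear elements of $\spp(W)$.

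Put $g_0=\diag(\varpi,1)\in\GL_2(E)$. Then $g_0\in G(F)$, $\mu(g_0)=\varpi$, and $g_0\sigma(g_0)=\varpi$ is central. In particular $g_0$ normalizes $H$.

\begin{lemma}\label{Herm}
For $X\in\q$, the operator $X^2$ is a scalar in $F$. The closed $H_1$-orbits in $\q$ are $\{0\}$ and the sets $\{X^2=c\}$, $c\in F^\times$.
\end{lemma}
\begin{proof}
The map $X\mapsto q_X$, where $q_X(u)=\omega(Xu,u)$, identifies $\q$ with the Hermitian forms on $E^2$, and
\begin{equation}\label{act}q_{\Ad(g)X}=\mu(g)\,q_X\circ g^{-1}.\end{equation}
The operator $X^2$ is $E$-linear and self-adjoint, hence scalar. The scalar lies in $F$ because it commutes with $X$. As an invariant quadratic form, $X^2$ is a non-zero multiple of $\det q_X$.

Non-degenerate Hermitian forms over $E$ with the same determinant are equivalent, by a matrix whose determinant has norm one. The determinant of a unitary group takes all values of norm one, so the forms are equivalent under $\SL_2(E)$. Finally, a form of rank one has $0$ in the closure of its orbit.
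\end{proof}

\subsection{Goodness and the failure of regularity}
\begin{proof}[Proof of Theorem \ref{B}(i)]
The operator $g\eps g^{-1}$ is self-adjoint and traceless. Splitting it into its linear and antilinear parts, we write $g\eps g^{-1}=\eps(t+X)$ with $t\in F$ and $X\in\q$. Squaring gives $X^2=t^2-1$. Since $\eps$ is semisimple, $g\mapsto(\mu(g),t,X)$ is an $H_1$-equivariant closed embedding of $G(F)/H_1$ in $F^\times\times F\times\q$.

By Lemma \ref{Herm}, a closed $H_1$-double coset is determined by $\mu(g)$ and $t=\frac14\tr(\eps^{-1}g\eps g^{-1})$. Both functions are $\sigma$-invariant, so $\sigma$ preserves each such coset. A closed $H(F)$-double coset is a finite union of closed $H_1$-double cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
We have $\Ad(g_0)^2=\Ad\diag(\varpi,\varpi^{-1})$, and $\Ad(g_0)$ preserves the quadratic form $X^2$. By Lemma \ref{Herm}, $g_0$ is admissible.

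On $R(\g^\sigma)=\{X^2\ne0\}$ each fiber of this form is a single $H_1$-orbit. Its invariant measure is the Leray measure, which $\Ad(g_0)$ preserves. By the localization principle \cite[\S1.4]{Ber}, these measures span a dense subspace of $\Sc^*(R(\g^\sigma))^{H_1}$. So $g_0$ acts trivially on that space.

Let $m$ be the Leray measure on the cone $\{X\ne0,\ X^2=0\}$. As $\dim\q=4$, dilation by $\varpi$ multiplies volumes on the cone by $|\varpi|^2$. So bounded sets have finite measure.

On the cone $q_X$ has rank one. Since $E/F$ is unramified, the sign $\eta(X)=(-1)^{\val q_X(u)}$ is the same for all $u$ with $q_X(u)\ne0$. By \eqref{act}, the non-zero distribution $\eta m$ on $\q$ is $H(F)$-invariant, and $\Ad(g_0)$ sends it to $-\eta m$.
\end{proof}

\subsection{Multiplicity}
Let $k'/k$ be the extension of residue fields. For invariants of unipotent representations in the following setting see \cite{Zh2}. We give a direct proof of what we need, valid in every characteristic.

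\begin{lemma}\label{Cusp}
Some irreducible cuspidal representation of $\Sp_4(k)$ has a non-zero $\SL_2(k')$-invariant functional.
\end{lemma}
\begin{proof}
The alternating $k$-bilinear forms on $k'^2$ form a split six-dimensional quadratic space under $\Pf$. Let $\langle\,,\rangle$ be the polar form. The forms $\omega_\alpha=\tr(\alpha\det)$, $\alpha\in k'$, make up an anisotropic plane $\Pi$, so $\Pi^\perp$ has Witt index one.

Fix $\alpha\notin k$. The orbit $\mathcal Y$ of $\omega_\alpha$ under $\Sp_4(k)=\Sp(\omega_1)$ is $\Sp_4(k)/\SL_2(k')$, and it contains $\omega_{\bar\alpha}$. The subgroup of transvections along a vector $u$ moves $\beta\in\mathcal Y$ along the line $\beta+kn$, where $n=\omega_1(u,\cdot)\wedge\beta(u,\cdot)$. We have $n\ne0$, because all non-zero forms in the span of $\omega_1$ and $\beta$ are non-degenerate. Also $\Pf(n)=\langle n,\beta\rangle=\langle n,\omega_1\rangle=0$.

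Define a function on $\mathcal Y$ by
$$f_\alpha(\beta)=1_{\Pf(\beta-\omega_\alpha)=0}-|k|\cdot1_{\beta=\omega_\alpha}.$$
On a line as above, $\Pf(\beta+cn-\omega_\alpha)=\Pf(\beta-\omega_\alpha)-c\langle n,\omega_\alpha\rangle$. If $\langle n,\omega_\alpha\rangle\ne0$, this vanishes at exactly one point and the line misses $\omega_\alpha$. So the sum of $f_\alpha$ over the line is $1$.

If $\langle n,\omega_\alpha\rangle=0$, the sum is $0$. This is clear when $\Pf(\beta-\omega_\alpha)\ne0$. Otherwise $\beta-\omega_\alpha$ and $n$ span a totally singular subspace of $\Pi^\perp$. So they are proportional, the line passes through $\omega_\alpha$, and the sum is $|k|-|k|$.

Since $\langle n,\omega_{\bar\alpha}\rangle=-\langle n,\omega_\alpha\rangle$, the function $f_\alpha-f_{\bar\alpha}$ has sum zero on every orbit of every transvection subgroup. Its value at $\omega_\alpha$ is $1-|k|\ne0$. The unipotent radical of each proper parabolic subgroup contains a transvection subgroup. So this function generates a cuspidal submodule of $\C[\mathcal Y]$, and any irreducible summand will do.
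\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(iii)]
Let $K\subset G(F)$ be the stabilizer of the self-dual lattice $\mathcal O_E^2$. Choose an irreducible representation of $\GSp_4(k)$ which contains the one from Lemma \ref{Cusp}. It is cuspidal. Inflate it to a representation $\kappa$ of $F^\times K$ on which $\varpi$ acts trivially.

The involution $h_0\in K$ has an eigenvector $\lambda$ among the $\SL_2(\mathcal O_E)$-invariant functionals on $\kappa$. If its eigenvalue is $-1$, twist $\kappa$ by $\nu\circ\mu$, where $\nu$ is a unitary character with $\nu(-1)=-1$. Now $\lambda$ is invariant under $K_H:=H(F)\cap F^\times K=\SL_2(\mathcal O_E)\rtimes\langle h_0\rangle$.

The compactly induced representation $\pi=\operatorname{c-Ind}_{F^\times K}^{G(F)}\kappa$ is irreducible and supercuspidal \cite[Proposition 6.6]{MP}, and it is unitary. The finite sum
$$\ell(\phi)=\sum_{h\in K_H\backslash H(F)}\lambda(\phi(h))$$
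defines a non-zero $H(F)$-invariant functional on $\pi$. Since $g_0$ normalizes $H(F)$, the functional $\ell\circ\pi(g_0)$ is invariant too. The first depends only on the values of $\phi$ where $\val\mu$ is even, and the second only on those where it is odd. So they are linearly independent. By Theorem \ref{AGimp} the pair is not a GK-pair.
\end{proof}

\begin{remark}
A product of good pairs is good. So over each non-Archimedean field the multiplicities of good symmetric pairs are unbounded.
\end{remark}

\appendix
\section{Defects of exceptional nilpotent orbits}\label{Tab}
The non-zero nilpotent orbits of $\bG^\theta(\C)$ in $\q_\C$ are determined by the conjugacy class of $h$. They were classified by Djokovi\'c \cite{Dj}; see also \cite[\S9.6]{CM}. There are $12$, $37$ and $22$ of them in types EIII, EVI and EVII. For each type we describe the weights of $h$ on $\h$ and $\q$, and list the value of \eqref{def} for every orbit. A star marks two orbits which are interchanged together with $\q^\pm$. For orbits of non-negative defect we add the Bala--Carter label.

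\subsection{Type EIII}
Here $\h_\C=\so_{10}\oplus\C$ and $h=(a_1,\dots,a_5;t)$. The roots of $\h$ take the values $\pm a_i\pm a_j$. The weights on $\q^+$ are $t+\frac12\sum\pm a_i$, with an even number of minus signs, and $\q^-$ is dual to $\q^+$.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{lr|lrl}
h&\df&h&\df&\\\hline
(\frac12,\frac12,\frac12,\frac12,\frac12;\frac34)^*&-22&(\frac52,\frac32,\frac12,\frac12,-\frac12;\frac34)^*&-3&\\
(1,0,0,0,0;\frac32)^*&-24&(2,2,2,2,1;\frac32)^*&0&A_3\\
(1,1,1,1,0;0)&-12&(4,0,0,0,0;0)&0&2A_2\\
(2,2,0,0,0;0)&-4&(4,4,2,2,0;0)&20&A_4
\end{array}$$

\subsection{Type EVI}
Here $\h_\C=\so_{12}\oplus\sll_2$ and $h=(a_1,\dots,a_6;b)$. The roots of $\h$ take the values $\pm a_i\pm a_j$ and $\pm b$. The weights on $\q$ are $\frac12\sum\pm a_i\pm\frac b2$, with an even number of minus signs among the $a_i$. One of the weights on the minuscule representation is $a_1+\frac b2$. We list the labels $n_1\dots n_6\ b$, where $n_i=a_i-a_{i+1}$ for $i\le4$, $n_5=a_5+a_6$ and $n_6=a_5-a_6$.
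$$\begin{array}{lr|lr|lr|lrl}
h&\df&h&\df&h&\df&h&\df&\\\hline
000010\ 1&-48&010100\ 2&-24&020020\ 2&-14&040040\ 8&-24&\\
010000\ 2&-44&010020\ 4&-36&000040\ 8&-64&004000\ 0&0&A_4+A_2\\
000100\ 0&-36&000120\ 2&-20&020040\ 4&-16&020240\ 4&0&D_5\\
000010\ 3&-47&400000\ 0&-24&201011\ 2&-12&020220\ 2&2&E_6(a_3)\\
010010\ 1&-31&000200\ 0&-16&040000\ 4&-20&400400\ 0&8&A_6\\
000000\ 4&-60&010110\ 1&-14&020200\ 0&-4&040400\ 4&12&E_6(a_1)\\
000020\ 2&-34&010030\ 1&-13&111110\ 1&-3&040440\ 8&8&E_6\\
020000\ 0&-28&010110\ 3&-21&201031\ 4&-10&&&\\
110001\ 1&-24&000040\ 0&-12&010310\ 3&-1&&&\\
200100\ 0&-8&000200\ 4&-28&000400\ 4&-4&&&
\end{array}$$

\subsection{Type EVII}
Write $\fe_7=\sll_6\oplus\sll_3\oplus(\Lambda^2\C^6\otimes\C^3)\oplus(\Lambda^2\C^6\otimes\C^3)^*$, with $\theta=\Ad\diag(i,i,i,-i,-i,-i)$. Every orbit meets $\sll_6$, and $h=\diag(a_1,a_2,a_3\,|\,b_1,b_2,b_3)$. Apart from zeros, the weights on $\h$ are $a_i-a_j$, $b_i-b_j$ and three copies of $\pm(a_i+b_j)$. The weights on $\q^+$ are $a_i-b_j$ and, for $i<j$, three copies of $a_i+a_j$ and of $-b_i-b_j$.
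$$\begin{array}{lr|lrl}
h&\df&h&\df&\\\hline
(1,0,0\,|\,0,0,-1)^*&-38&(3,0,-1\,|\,1,0,-3)^*&-2&\\
(1,1,0\,|\,0,-1,-1)^*&-38&(3,1,-1\,|\,1,-1,-3)^*&-10&\\
(1,0,-1\,|\,1,0,-1)&-22&(2,0,-2\,|\,2,0,-2)&6&2A_2\\
(1,1,1\,|\,{-1},-1,-1)^*&-54&(3,-1,-1\,|\,1,1,-3)^*&6&(A_3+A_1)''\\
(1,1,-1\,|\,1,-1,-1)^*&-22&(4,0,-4\,|\,2,-2,0)&30&A_4\\
(2,0,-2\,|\,0,0,0)&-10&(5,1,-3\,|\,3,-1,-5)^*&30&A_5''\\
(2,1,-2\,|\,0,0,-1)^*&-6&&&
\end{array}$$

\end{document}
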